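# THE ANDERSEN–MASBAUM–UENO CONJECTURE FOR SURFACE GROUPS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that pushing a marked point along a loop that is not a power of a simple loop gives a mapping class of infinite order in the $SU(2)$ and $SO(3)$ quantum representations, at every sufficiently large level. This is the Andersen–Masbaum–Ueno conjecture for surface groups. We compute traces by cutting $\Sigma\times S^1$ into elementary pieces, and remove a sign problem in their classical limit by means of a spin structure.

## 0. INTRODUCTION

Dehn twists have finite order in the quantum representations of mapping class groups. Andersen, Masbaum and Ueno conjectured in [AMU] that a mapping class with a pseudo-Anosov piece has infinite order at all sufficiently large levels, for a suitable coloring of the marked points.

This paper proves the conjecture for the whole kernel of the Birman exact sequence, on every orientable surface. This kernel is the surface group, acting by pushing a marked point. We show that *a loop has infinite order at all large levels if and only if it is not a power of a simple loop*. In that case, at every large level, some Galois conjugate of its matrix has an eigenvalue of modulus greater than $6$. The precise statements are Theorems 5.1 and 5.2.

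The conjecture is known for the four-holed sphere [AMU], for the one-holed torus [S1], and for certain homologically defined classes on punctured spheres ([EJ], [S2]). Further families come from fibered links whose Turaev–Viro invariants grow exponentially [DK]. At prime levels, it has been announced for the derived subgroup of the Johnson kernel ([D], which we quote from memory).

The quantum representations of surface groups were introduced by Koberda and Santharoubane [KS], who showed that their image is infinite. The closest earlier work is that of Marché and Santharoubane [MS], who posed the problem solved here. They showed that the normalized trace of a loop converges to the value of a Laurent polynomial, and that the conjecture follows when this polynomial is large somewhere on the unit circle. By estimating its degree they settled the loops that they call Euler-incompressible. To our knowledge the general case has remained open.

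We keep their criterion, but evaluate the polynomial at $A=-1$, and do so for all powers of the loop at once. The method uses two ideas that have analogues in the construction of a topological quantum field theory with corners in [G] (see also [Wa]).

The first idea is to localize a computation on the pieces of a decomposition of the surface into annuli and pairs of pants. It shows that the value at $A=-1$ is the constant term of a classical trace function, expanded in the Chebyshev basis.

The second idea is to remove a sign problem by putting extra structure on the surface. In [G] the structure consists of bands indexed by the Klein group. Here the problem is that the constant terms are sums with both signs, and the structure is a spin structure, used as in [Ba]. Once it is chosen, a positivity theorem of D. Thurston [Th] excludes cancellations. The constant terms then grow too fast for a matrix whose eigenvalues lie on the unit circle.

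We do not prove the conjecture for arbitrary mapping classes. In particular, the method says nothing about pseudo-Anosov maps of closed surfaces without marked points.

## 1. COLORED SURFACES AND POINT-PUSHING MAPS

We use the theory $(V_p,Z_p)$ of [BHMV], where $A$ is a primitive $2p$-th root of unity. Even $p$ gives the $SU(2)$ theory and odd $p$ gives the $SO(3)$ theory. Throughout, $p$ is large.

Let $S$ be a compact, connected, oriented surface, and let $*$ be a banded point in its interior. Fix an integer $m\geq 1$ and color $*$ by $2m$. For a coloring $c$ of the boundary components, denote the associated vector space by $V_p(S;c,2m)$. We omit $c$ when $S$ is closed. Colored boundary components and colored marked points play the same role.

**Definition:** An element $\gamma\in\pi_1(S,*)$ is a *simple power* if it is freely homotopic to a power of a simple closed curve. The identity is a simple power.

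**Definition:** The operator $\rho_A(\gamma)$ on $V_p(S;c,2m)$ is the one defined by the cylinder $S\times[0,1]$ containing the banded arc $t\mapsto(\gamma(t),t)$, colored by $2m$.

A change in the framing of the arc multiplies $\rho_A(\gamma)$ by a root of unity, which will never matter. Up to such factors and the convention for composing loops, $\rho_A$ is the quantum representation restricted to the point-pushing subgroup.

Pushing $*$ along a simple loop is the product of two commuting Dehn twists of opposite signs. If $\gamma$ is not a simple power, the point-pushing map is pseudo-Anosov on the subsurface filled by $\gamma$ [Kr].

**Proposition 1.1.** *a) If $\gamma$ is a simple power, then $\rho_A(\gamma)$ has finite order.*

*b) For every $\gamma$, the determinant of $\rho_A(\gamma)$ is a root of unity.*

*c) Suppose that $\rho_A(\gamma)$ has an eigenvalue of modulus greater than $1$ for one primitive $2p$-th root $A$. Then, for every primitive $2p$-th root $A$, no positive power of $\rho_A(\gamma)$ is a scalar.*

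**Proof:** Dehn twists act with finite order, which gives a). Part b) follows because simple loops generate $\pi_1(S,*)$.

If a power of $\rho_A(\gamma)$ is a scalar, all eigenvalues have the same modulus, and this modulus is $1$ by b). In a basis of colored graphs, the matrices $\rho_A(\gamma)$ have entries in $\mathbf Q(A)$, and those for the different primitive roots are Galois conjugate. So having a scalar power does not depend on $A$. This proves c). $\Box$

## 2. THE CONSTANT TERM AND THE SIGN PROBLEM

In Sections 2, 3 and 4, $\Sigma$ is a closed oriented surface of genus $g\geq2$, and $\pi=\pi_1(\Sigma,*)$.

Let $K(M)$ be the Kauffman bracket skein module of a 3-manifold $M$ over $\mathbf Z[A^{\pm1}]$. Let $K_+$ and $K_-$ be the specializations of $K(\Sigma\times[0,1])$ at $A=1$ and $A=-1$. These are commutative rings, with the multicurves on $\Sigma$ as a basis.

The Chebyshev polynomials $T_n$ and $S_n$ are defined by
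$$T_n(x+x^{-1})=x^n+x^{-n},\qquad S_n(x+x^{-1})=x^n+x^{n-2}+\dots+x^{-n}.$$

We recall some facts from [PS]. At $A=-1$, the class of a link depends only on the free homotopy classes of its components, and the skein module depends functorially on the fundamental group. Write $-t_\gamma\in K_-$ for the class of a knot representing $\gamma\in\pi$. Then
$$t_1=2,\qquad t_\gamma t_\delta=t_{\gamma\delta}+t_{\gamma\delta^{-1}},\qquad t_{\gamma^n}=T_n(t_\gamma).$$
Every homomorphism $\varrho:\pi\to SL(2,\mathbf C)$ defines a ring homomorphism $K_-\to\mathbf C$ sending $t_\gamma$ to $\operatorname{tr}\varrho(\gamma)$.

**Definition:** The *Chebyshev basis* of $K_\pm$ consists of the products
$$b=T_{a_1}(\alpha_1)\cdots T_{a_k}(\alpha_k),\qquad k\geq0,\quad a_i\geq1,$$
where $\alpha_1,\dots,\alpha_k$ are disjoint, essential, pairwise nonparallel simple closed curves. We put $k(b)=k$. The case $k=0$ gives $b=1$. The *constant term* $\operatorname{CT}(v)$ of an element $v$ is its coefficient on $1$.

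**Definition:** If $t_\gamma=\sum_b n_b\,b$ is the expansion in the Chebyshev basis, the *weight* of $\gamma$ is the integer
$$N(\gamma)=\sum_b|n_b|\,2^{k(b)}.$$

We shall need lower bounds for $\operatorname{CT}(t_\gamma^{2n})$. In $K_-$ the terms that make up this number have both signs, so we fix a spin structure on $\Sigma$. By [Ba] it determines a ring isomorphism $K_-\to K_+$ that multiplies each link by a sign. This isomorphism sends each Chebyshev basis element to plus or minus itself, and it preserves $\operatorname{CT}$. In $K_+$ we have the following result.

**Theorem 2.1** (D. Thurston, [Th, Theorems 1 and 2]). *a) The product of two elements of the Chebyshev basis of $K_+$ is a linear combination of that basis with nonnegative integer coefficients.*

*b) In the expansion of any link diagram in this basis, all nonzero coefficients have the same sign.*

Call an element of $K_+$ *nonnegative* if all its coefficients are nonnegative. By b), the image of $t_\gamma$ in $K_+$ is $\pm y_\gamma$, where $y_\gamma=\sum_b|n_b|\,b$. By a), products of nonnegative elements are nonnegative, and
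$$\operatorname{CT}(vv')\geq\operatorname{CT}(v)\operatorname{CT}(v')\qquad\text{for nonnegative }v,v'.\tag{2.1}$$

We shall also use the identity
$$x^{2n}=\binom{2n}{n}+\sum_{j=1}^n\binom{2n}{n-j}T_{2j}(x).\tag{2.2}$$
Applied to each factor of a basis element $b$, it gives
$$\operatorname{CT}(b^{2j})=\binom{2j}{j}^{k(b)}\geq\frac{(2^{k(b)})^{2j}}{(2j+1)^{k(b)}}.\tag{2.3}$$

**Proposition 2.2.** *If $\gamma\neq1$, then $t_\gamma$ is not a constant. If $\gamma$ is not a simple power, then $N(\gamma^m)\geq3$ for every $m\geq1$.*

**Proof:** The trace of $\gamma\ne1$ is $2$ in the trivial representation. It has modulus greater than $2$ in a lift to $SL(2,\mathbf R)$ of a Fuchsian representation. So $t_\gamma$ is not a constant.

It follows that $N(\gamma)\geq2$, with equality only if $t_\gamma=\pm T_a(\alpha)$ for a simple closed curve $\alpha$. Suppose this is the case. Evaluating at Fuchsian representations gives
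$$\ell(\gamma)=a\,\ell(\alpha)$$
for the geodesic lengths in every hyperbolic metric. Choose a metric in which $\ell(\alpha)$ is very small. A sufficiently short closed geodesic is a power of a simple one [Bu, Chapter 4], so $\gamma$ is a simple power.

Finally, $\gamma$ and $\gamma^m$ have the same underlying primitive geodesic. Hence one of them is a simple power if and only if the other is. $\Box$

For $\gamma\neq1$ and $n\geq1$, put
$$c_n(\gamma)=\operatorname{CT}\big(T_{2n}(t_\gamma)\big).$$
Note that $c_n(\gamma^m)=c_{mn}(\gamma)$.

**Proposition 2.3.** *Let $\gamma\neq1$.*

*a) We have $c_n(\gamma)\geq0$ for all $n$.*

*b) Suppose that $c_n(\gamma)\leq CR^n$ for all $n$, where $C\geq 1$ and $R\geq1$. Then*
$$R^{1/2}+R^{-1/2}\geq N(\gamma).$$

**Proof:** a) We have $c_n(\gamma)=\operatorname{CT}(y_{\gamma^n}^2)-2$. By Proposition 2.2, the element $y_{\gamma^n}$ contains a basis element $b\neq1$. Theorem 2.1 and (2.3) give
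$$\operatorname{CT}(y_{\gamma^n}^2)\geq\operatorname{CT}(b^2)\geq2.$$

b) Write $y_\gamma=b_1+\dots+b_s$, with repetitions allowed. Put $k_i=k(b_i)$ and $\kappa=\sum_i k_i$. Expand $y_\gamma^{2n}$ by the multinomial formula and keep only the terms in which all exponents are even. By (2.1) and (2.3),
$$\operatorname{CT}(y_\gamma^{2n})\geq\frac1{(2n+1)^\kappa}\sum_{j_1+\dots+j_s=n}\frac{(2n)!}{(2j_1)!\cdots(2j_s)!}\prod_i(2^{k_i})^{2j_i}.$$
The last sum is the average of $(\pm2^{k_1}\pm\dots\pm2^{k_s})^{2n}$ over all choices of signs. Therefore
$$\operatorname{CT}(t_\gamma^{2n})=\operatorname{CT}(y_\gamma^{2n})\geq\frac{N(\gamma)^{2n}}{2^s(2n+1)^\kappa}.$$

On the other hand, (2.2) and the hypothesis give
$$\operatorname{CT}(t_\gamma^{2n})\leq\binom{2n}{n}+C\sum_{j=1}^n\binom{2n}{n-j}R^j\leq C\,(R^{1/2}+R^{-1/2})^{2n}.$$
Take $2n$-th roots and let $n\to\infty$. $\Box$

## 3. THE BASIC DATA FOR $\Sigma\times S^1$

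In this section we describe the pieces into which links in $\Sigma\times S^1$ will be cut, and the invariants of these pieces.

Denote by $z$ a fiber $\{\mathrm{pt}\}\times S^1$ with the product framing, and by $z^k$ the union of $k$ such fibers. For a simple closed curve $\alpha\subset\Sigma$, let $(1,0)$ be the curve $\alpha$ and $(0,1)$ the fiber on the torus $\alpha\times S^1$. For $(a,b)\neq(0,0)$, with $e=\gcd(a,b)$, put
$$(a,b)_T=T_e\big((a/e,b/e)\big).$$
These elements and the empty link span the skein module of the thickened torus [FG].

**Definition:** A *standard skein* in $\Sigma\times S^1$ consists of

- a family of disjoint annuli in $\Sigma$, whose cores $\alpha_i$ are essential and pairwise nonparallel;
- an element $(a_i,b_i)_T$ placed over the $i$-th annulus, for each $i$;
- finitely many fibers over the complement of the annuli.

It is *horizontal* if some $a_i\neq0$. Otherwise it is a polynomial in $z$.

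The following reduction is the one used for arrow diagrams in [DM] and [MS].

**Lemma 3.1.** *The standard skeins span $K(\Sigma\times S^1)$ over $\mathbf Z[A^{\pm1}]$.*

**Proof:** Put a link in general position. Its projection to $\Sigma$ then has only transverse double points, and the two points above each of them lie outside $\Sigma\times\{1\}$. Apply the skein relation above every double point. We obtain a combination of links whose projections are embedded.

For such a link, enclose each parallel family of essential components of the projection in one annulus. Enclose the remaining contractible components in disks. The link now lies in a disjoint union of thickened tori and solid tori. The skein module of each solid torus is spanned by the powers of $z$. That of each thickened torus is spanned by the empty link and the $(a,b)_T$. $\Box$

Put $q=A^2$, a primitive $p$-th root of unity. Call the integers $d$ with $1\leq d<p/2$ *labels*, and set
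$$s_d=|q^d-q^{-d}|=|q^{2d}-1|,\qquad w_d=p/s_d^2.$$
We need three standard facts about $V_p$.

*The torus* [BHMV]. Let $f_d$ be the vector given by the solid torus whose meridian is the fiber and whose core is decorated by $S_{d-1}$. As $d$ runs over the labels, these vectors form a basis that is orthonormal for the gluing pairing. For arbitrary $d\in\mathbf Z$, the vector $f_d$ depends, up to sign, only on $\pm d$ modulo $p$. It vanishes when $p\mid2d$.

*Annuli* ([FG], [GU]). The skein $(a,b)_T$ acts by
$$(a,b)_T\,f_d=\xi f_{d+a}+\xi'f_{d-a},\tag{3.1}$$
where $\xi$ and $\xi'$ are, up to sign, powers of $A$.

*The other pieces.* For a connected surface $F$ we have
$$Z_p(F\times S^1,z^k)=\sum_d\xi_d\,w_d^{-\chi(F)/2}(-q^d-q^{-d})^k\,f_d\otimes\dots\otimes f_d.\tag{3.2}$$
Here there is one tensor factor for each boundary component, and $|\xi_d|=1$.

Formula (3.2) is the Verlinde formula. For a pair of pants it says that the $S$-move diagonalizes the fusion rules, and the general case follows by gluing. On closed products we use the normalization in which $Z_p$ computes traces. Then $\xi_d=1$ for closed $F$, and in particular
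$$\dim V_p(\Sigma)=\sum_dw_d^{\,g-1}.$$

The numbers $q^{2d}$ are distinct nontrivial $p$-th roots of unity, and one of $e^{\pm4\pi i/p}$ is among them. Since $2g-3\geq1$, it follows that
$$\dim V_p(\Sigma)\geq p^{g-1}\Big(\frac p{4\pi}\Big)^{2g-2},\qquad\sum_ds_d^{-(2g-3)}=O(p^{2g-3}\log p).$$
Consequently, uniformly in the primitive root $A$,
$$E_p:=p^{g-1}\sum_ds_d^{-(2g-3)}=o\big(\dim V_p(\Sigma)\big).\tag{3.3}$$

## 4. THE LIMIT OF THE TRACES

Let $u$ be a point of the unit circle that is not a root of unity. The primitive $2p$-th roots of unity become dense in the circle as $p\to\infty$. So we can choose one of them, $A_p$, for each $p$, in such a way that $A_p\to u$. For $L\in K(\Sigma\times S^1)$, put
$$\tau_p(L)=\frac{Z_p(\Sigma\times S^1,L)}{\dim V_p(\Sigma)}\qquad\text{at }A=A_p.$$

**Lemma 4.1.** *a) For every $k\geq 0$, we have $\tau_p(z^{2k})\to4^k$.*

*b) For every horizontal standard skein $L$, we have $\tau_p(L)\to0$.*

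**Proof:** a) We have
$$(q^d+q^{-d})^{2k}=(4-s_d^2)^k=4^k+O(s_d).$$
By (3.2), it follows that $Z_p(\Sigma\times S^1,z^{2k})=4^k\dim V_p(\Sigma)+O(E_p)$. Now apply (3.3).

b) Let $F_1,\dots,F_h$ be the components of the complement of the annuli. Their Euler characteristics $\chi_j$ are negative and add up to $2-2g$.

Cut $\Sigma\times S^1$ along the boundaries of the thickened tori, and apply (3.1) and (3.2). This gives
$$|Z_p(\Sigma\times S^1,L)|\leq C\,p^{g-1}\sum_{(d_1,\dots,d_h)}\ \prod_{j=1}^hs_{d_j}^{-|\chi_j|},\tag{4.1}$$
where $C$ depends only on $L$. The sum runs over the labelings such that
$$d_{j'}\equiv\pm d_j\pm a_i\pmod p$$
whenever the $i$-th annulus joins $F_j$ to $F_{j'}$. The case $j=j'$ is allowed. Since $\Sigma$ is connected, at most $4^{h-1}$ of these labelings take a given value on a given $F_j$.

Choose an annulus with $a_i\neq0$, joining $F_j$ to $F_{j'}$. The triangle inequality gives
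$$s_{d_j}+s_{d_{j'}}\geq|q^{2a_i}-1|.$$
The right-hand side tends to $|u^{4a_i}-1|>0$. So for large $p$, in each term of (4.1), one of the $2g-2$ factors of the form $s_d^{-1}$ is bounded by a constant depending only on $L$ and $u$.

The product of the other $2g-3$ factors is at most $\sum_js_{d_j}^{-(2g-3)}$. Hence the right-hand side of (4.1) is $O(E_p)$, and (3.3) concludes the proof. $\Box$

The module $K(\Sigma\times S^1)$ is graded by $H_1(\Sigma\times S^1;\mathbf Z/2)$. Call its elements of degree zero *even*.

At $A=-1$, the projection to $\Sigma$ induces a linear map
$$\operatorname{pr}:K(\Sigma\times S^1)|_{A=-1}\longrightarrow K_-.$$
It sends a link to the product of the elements $-t_\delta$, where $\delta$ runs over the projections of its components.

Part a) of the next theorem is due to Marché and Santharoubane [MS]. We include its proof because part b) depends on the form of the polynomial.

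**Theorem 4.2.** *For every even $L\in K(\Sigma\times S^1)$ there is a polynomial $P_L\in\mathbf Z[A^{\pm1}]$ with the following properties.*

*a) For every $u$ and $(A_p)$ as above, $\tau_p(L)\to P_L(u)$.*

*b) $P_L(-1)=\operatorname{CT}(\operatorname{pr}L)$.*

**Proof:** Standard skeins are homogeneous for the grading, and the fiber is nonzero in homology modulo $2$. So Lemma 3.1 gives a finite expansion
$$L=\sum_kQ_k(A)\,z^{2k}+\sum_\nu Q'_\nu(A)\,L_\nu,$$
where the coefficients are Laurent polynomials and the $L_\nu$ are horizontal. Define
$$P_L=\sum_k4^kQ_k.$$
Part a) follows from Lemma 4.1.

For b), note that $\operatorname{pr}z=-2$. If $a_i\neq0$, the skein $(a_i,b_i)_T$ projects to $\pm T_{|a_i|}(\alpha_i)$. If $a_i=0$, it projects to an integer.

Thus $\operatorname{pr}L_\nu$ is a multiple of a Chebyshev basis element different from $1$, and its constant term is zero. On the other hand, $\operatorname{pr}z^{2k}=4^k$. This proves b). $\Box$

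## 5. THE VERIFICATION OF THE CONJECTURE

For $\gamma\in\pi$, let $R_p(\gamma)$ be the largest modulus of an eigenvalue of $\rho_A(\gamma)$ on $V_p(\Sigma;2m)$, as $A$ runs over the primitive $2p$-th roots of unity.

**Theorem 5.1.** *Let $\Sigma$ be a closed surface of genus at least $2$, let $m\geq1$, and suppose that $\gamma\in\pi_1(\Sigma,*)$ is not a simple power. Then $R=\liminf_{p\to\infty}R_p(\gamma)$ satisfies*
$$R^{1/2}+R^{-1/2}\geq N(\gamma^m)\geq3,\qquad\text{and so}\qquad R\geq\frac{7+3\sqrt5}2.$$
*In particular, for all sufficiently large $p$ and every primitive $2p$-th root $A$, the operator $\rho_A(\gamma)$ has infinite order, even projectively.*

**Proof:** By Proposition 1.1 b) we have $R\geq1$. We may assume that $R$ is finite.

Let $L_n$ be the knot $t\mapsto(\gamma^n(t),t)$ in $\Sigma\times S^1$, with any framing, decorated by $S_{2m}$. It is even, because $S_{2m}$ is an even polynomial. Its invariant is the trace of $\rho_A(\gamma)^n$, up to a root of unity. Hence
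$$|\tau_p(L_n)|\leq\frac{\dim V_p(\Sigma;2m)}{\dim V_p(\Sigma)}\,R_p(\gamma)^n.$$
The quotient of dimensions equals $\tau_p(S_{2m}(z))$. By Lemma 4.1 it tends to $S_{2m}(2)=2m+1$.

Fix $n$, and let $p\to\infty$ along a sequence for which $R_p(\gamma)\to R$. Theorem 4.2 a) gives
$$|P_{L_n}(u)|\leq(2m+1)R^n.$$
This holds for every $u$ on the unit circle that is not a root of unity. By continuity it also holds at $u=-1$.

Now $\operatorname{pr}L_n=S_{2m}(t_{\gamma^n})$, and $S_{2m}=1+T_2+T_4+\dots+T_{2m}$. By Theorem 4.2 b) and Proposition 2.3 a),
$$P_{L_n}(-1)=1+\sum_{j=1}^mc_{jn}(\gamma)\geq c_{mn}(\gamma)=c_n(\gamma^m).$$
Therefore $c_n(\gamma^m)\leq(2m+1)R^n$ for every $n$.

Proposition 2.3 b), applied to $\gamma^m$, gives $R^{1/2}+R^{-1/2}\geq N(\gamma^m)$. Proposition 2.2 gives $N(\gamma^m)\geq3$. Since $R\geq1$, the lower bound for $R$ follows. The last assertion follows from Proposition 1.1 c). $\Box$

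**Theorem 5.2.** *Let $S$ be any compact, connected, oriented surface, let $m\geq1$, and let $\gamma\in\pi_1(S,*)$.*

*a) If $\gamma$ is a simple power, then $\rho_A(\gamma)$ has finite order for every level and every coloring.*

*b) Otherwise, for every sufficiently large $p$, there is a coloring $c$ of $\partial S$ for which $\rho_A(\gamma)$ has infinite projective order on $V_p(S;c,2m)$.*

**Proof:** Part a) is Proposition 1.1 a).

In case b) we have $\chi(S)<0$, because on the other surfaces every loop is a simple power. Glue a one-holed torus $H$ to each boundary component of $S$. The result is a closed surface $\Sigma$ of genus at least $2$.

Give $\Sigma$ a hyperbolic metric in which $\partial S$ is geodesic. The geodesic representing $\gamma$ in $S$ also represents it in $\Sigma$. So $\gamma$ is not a simple power in $\Sigma$.

The gluing axiom gives
$$V_p(\Sigma;2m)=\bigoplus_cV_p(S;c,2m)\otimes\bigotimes_iV_p(H;c_i),$$
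and $\rho_A(\gamma)$ acts on the first factor of each summand. By Theorem 5.1, for large $p$ and a suitable $A$, it has an eigenvalue of modulus greater than $1$ on one of these factors. Apply Proposition 1.1 c). $\Box$

**Corollary 5.3.** *Let $f$ be a pure mapping class of a surface with marked points, and suppose that $f$ has finite order after one marked point is forgotten. Then the Andersen–Masbaum–Ueno conjecture holds for $f$, in both the $SU(2)$ and the $SO(3)$ theory. In particular, it holds for all Brunnian mapping classes.*

**Proof:** By the Birman exact sequence, a positive power of $f$ is the point-pushing map along some loop $\gamma$. If $f$ has a pseudo-Anosov piece, this power is not a multitwist, so $\gamma$ is not a simple power. Apply Theorem 5.2, regarding the other marked points as boundary components. $\Box$

The polynomial of [MS] itself detects simple curves.

**Corollary 5.4.** *Let $\Sigma$ be closed of genus at least $2$, let $\gamma\neq1$, and take $m=1$. Then $P_{L_1}(-1)\geq1$, with equality if and only if $\gamma$ is a simple power.*

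**Proof:** We have $P_{L_1}(-1)=\operatorname{CT}(y_\gamma^2)-1$. For a simple power, $y_\gamma=T_a(\alpha)$, and the value is $1$.

Otherwise $N(\gamma)\geq3$. Then either $y_\gamma$ is a basis element $b$ with $k(b)\geq2$, or it is a sum of at least two basis elements, not all equal to $1$. In both cases Theorem 2.1 and (2.3) give $\operatorname{CT}(y_\gamma^2)\geq3$. $\Box$

**Remark.** Let $\gamma$ be a figure-eight curve in a pair of pants whose boundary curves $\alpha_1,\alpha_2,\alpha_3$ are essential and pairwise nonparallel in $\Sigma$. Resolving the crossing gives $y_\gamma=\alpha_1\alpha_2+\alpha_3$, so $N(\gamma)=6$. For the color $2$, Theorem 5.1 yields $R\geq(3+2\sqrt2)^2$. This is the square of the stretch factor of the point-pushing map on the pair of pants.
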